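# Steenrod's realization problem modulo torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which finitely generated simply connected graded rings are the integral cohomology of a space modulo torsion. The only obstruction is the existence of Steenrod operations on some overring modulo almost every prime, and we translate this into an embedding condition in commutative algebra. We also show that there is no obstruction at any finite set of primes, even without finite generation. This extends Quillen's rational realization theorem to semilocal coefficients. As consequences, every simply connected torsion-free ring of finite rank is realized by a finite complex, and realizability of homogeneous coordinate rings is governed by unirationality.

## 1. Introduction

Graded rings are graded-commutative. Call a graded ring $A$ *admissible* if $A^0=\mathbb Z$, $A^1=0$, and every $A^n$ is free of finite rank. Call it *realizable* if $A\cong H^*(X;\mathbb Z)/\text{torsion}$ for some space $X$. We write $A_k=A\otimes k$. "Almost all" means all but finitely many.

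### Previous results

Steenrod [St] asked which graded rings are cohomology rings. Over $\mathbb Q$, Quillen [Q] showed that every simply connected algebra of finite type is one. Over $\mathbb Z$ the answer is known only for special families. These include polynomial rings (Andersen–Grodal [AG]), monomial rings generated in degree 2 (Trevisan [Tr], Bahri–Bendersky–Cohen–Gitler [BBCG]), and some graded Stanley–Reisner rings (Takeda [Ta], Stanley–Takeda [ST]).

So and Stanley [SS] posed the problem of classifying cohomology rings modulo torsion. They realized every quotient of a free graded-commutative ring on finitely many generators by a monomial ideal. They also asked whether every connected ring of finite type (necessarily torsion-free) is realizable. To my knowledge, theirs is the strongest previous result on this problem.

### New results

**Definition.** A finitely generated connected graded algebra over a field $k$ is *toral* if it embeds in a finite product of algebras $B[t_1,\dots,t_r]$, where $|t_j|=2$ and each $B$ is a finite-dimensional connected graded $k$-algebra.

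**Theorem A.** For a finitely generated admissible ring $A$, the following are equivalent.

1. $A$ is realizable.
2. $A$ is realizable by a simply connected CW complex with finitely many cells in each dimension.
3. For almost all primes $p$, the graded algebra $A/p$ embeds in an unstable algebra over the mod $p$ Steenrod algebra.
4. For almost all primes $p$, $A/p$ is toral.
5. $A_\Bbbk$ is toral for every nonprincipal ultraproduct $\Bbbk$ of the fields $\mathbb F_p$.

In (3), the image need not be closed under Steenrod operations.

**Theorem B.** Let $S$ be a finite set of primes. Every connected graded $\mathbb Z_{(S)}$-algebra that vanishes in degree 1 and is finite free in each degree is isomorphic to $H^*(X;\mathbb Z_{(S)})/\text{torsion}$ for a simply connected CW complex $X$ of finite type.

**Corollary C.** Realizability of a finitely generated admissible ring $A$ depends only on $A_{\mathbb Q}$. It passes to finitely generated subrings, and it holds whenever $A_{\mathbb Q}$ is toral. Every admissible ring of finite rank is realized by a finite simply connected complex.

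Call an ideal of $\operatorname{Sym}V$ *cylindrical* if it is generated by a proper homogeneous ideal of finite codimension in $\operatorname{Sym}W$, for some subspace $W\subset V$.

**Corollary D.** Let $A$ be admissible and generated in degree 2, with $A_{\mathbb Q}=\operatorname{Sym}(V)/I$. Then $A$ is realizable if and only if $I$ is a finite intersection of cylindrical ideals. If $A$ is reduced, this says that $\operatorname{Spec}A_{\mathbb Q}$ is a union of rational linear subspaces.

**Corollary E.** Let $Z\subset\mathbb P^g_{\mathbb Q}$ be a geometrically integral variety. Let $A(Z,d)$ be the image of $\mathbb Z[x_0,\dots,x_g]$ in its homogeneous coordinate ring, graded by $|x_i|=2d$. Then $A(Z,d)$ is realizable if and only if, for almost all $p$, the reduction of $Z$ has a dominant parametrization by forms of degree $d$ over $\mathbb F_p$. In particular:

- if $Z$ is unirational over $\mathbb Q$, then $A(Z,d)$ is realizable for all large $d$;
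- if some $A(Z,d)$ is realizable, then $Z$ is unirational over $\overline{\mathbb Q}$.

For example, with generators of degree $2d$, the ring $\mathbb Z[x,y,z]/(x^3+y^3+z^3)$ is never realizable. The ring $\mathbb Z[x,y,z]/(x^2+y^2+z^2)$ is realizable exactly when $d\ge2$, although the conic has no rational point.

So the question of So and Stanley has a negative answer. That much is elementary. In a realization of $A=\mathbb Z[x,y]/(x^2+y^2)$ with $|x|=|y|=2$, the relation would hold in mod $p$ cohomology for almost all $p$. For $p\equiv3\pmod 4$, applying $\mathcal P^1$ would give $4x^{p+1}=0$ in $A/p$, which is false. The substance of this paper is the construction of spaces.

Monomial rings are toral over $\mathbb Q$, because a monomial ideal is an intersection of ideals generated by powers of variables. Corollary C therefore recovers the realizations of [SS] when no generator has degree 1. Like Quillen, we assume $A^1=0$. We do not assert the multiplicative splitting that [SS] obtains for monomial rings.

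### Method

We build a bigraded model of $A_{\mathbb Q}$, in the sense of Halperin–Stasheff [HS], as a simplicial affine space. This uses the polynomial models proposed by Grothendieck and developed by Ekedahl [E]. The space $X$ is its set of integral points for a suitable scaling of the coordinates.

At a single prime, we show that congruence conditions absorb the denominators of rational cycles in all degrees at once (§3). The comparison of lattices used there is in the spirit of Lazard [Laz]. To combine all primes, each coordinate must be rescaled at only finitely many of them. Toral embeddings make this possible (§5). They are obtained from Lannes' $T$-functor (§4), following the detection philosophy of Henn–Lannes–Schwartz [HLS].

## 2. Polynomial towers

We write $N$ for the exact functor of normalized chains or cochains. We use two standard facts about levelwise finite free simplicial modules; see [DP] and [I, I.4.3.2].

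- **(S1)** If $V_0=0$, then $H_i(\operatorname{Sym}^jV)=0$ for $i<j$.
- **(S2)** If $NV$ and $NV'$ vanish above degrees $m$ and $m'$, then $N(V\otimes V')$ vanishes above $m+m'$. The same holds for cosimplicial modules.

### 2.1 Towers

For $m\ge1$, let $E(m)_l$ and $K(m)_l$ be the affine spaces of normalized $m$-cochains and $m$-cocycles on $\Delta^l$. They form an exact sequence of simplicial linear spaces over $\mathbb Z$:
$$0\to K(m)\to E(m)\to K(m+1)\to0 .$$
Fix bases and a splitting in each simplicial degree. The complex $NK(m)$ is $\mathbb Z$ in degree $m$. The complex $NE(m)$ is contractible and lies in degrees $m,m+1$.

If $\mathcal Y$ is a simplicial affine scheme with cosimplicial coordinate ring $O(\mathcal Y)$, then maps $\mathcal Y\to E(m)$ are elements of $N^mO(\mathcal Y)$. Maps to $K(m)$ are cocycles.

A *tower* over a ring is built from a point by successively adjoining generators, finitely many of each weight. To adjoin a generator $v$ of *degree* $m\ge1$ and *weight* $w\ge m$ to $\mathcal Y$, choose a cocycle $c\in N^{m+1}O(\mathcal Y)$ homogeneous of weight $w$, and form
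$$\mathcal Y'=\mathcal Y\times_{K(m+1)}E(m).$$
Then $v\in N^mO(\mathcal Y')$ is the tautological cochain, and $dv=c$. Levelwise $\mathcal Y'=\mathcal Y\times K(m)$, and the new coordinates get weight $w$. All structure maps preserve weights. If $w=m$, we require $c=0$ and call $v$ *basic*.

For a tower over $R=\mathbb Z$, $\mathbb Z_{(p)}$ or $\mathbb Z_p$, let $\operatorname{Int}(\mathcal Y)\subset O(\mathcal Y)\otimes\mathbb Q$ consist of the polynomials that take values in $R$ on $R$-points. In coordinates $u_s$ it has the $R$-basis $\prod_s\binom{u_s}{\alpha_s}$.

The next lemma is essentially due to Ekedahl [E, §2].

**Lemma 2.1.** Let $\mathcal Y$ be a tower over $\mathbb Z$ with finitely many generators in each degree. Then $\mathcal Y(\mathbb Z)$ has finitely generated homology groups, and $N\operatorname{Int}(\mathcal Y)\to C^*(\mathcal Y(\mathbb Z);\mathbb Z)$ is a quasi-isomorphism.

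*Proof.* In any finite range of simplicial degrees the tower agrees with a finite one, so assume it is finite. It is an iterated principal fibration with fibres $K(\mathbb Z,m)$, which gives the first assertion.

Let $C(\mathcal Y)$ be the cone of the comparison map. It is acyclic for $E(m)$, which is linearly contractible. It is also acyclic for $K(1)$. Indeed, by Vandermonde's identity $N\operatorname{Int}K(1)$ is the cobar complex of the tensor coalgebra on one generator, so its cohomology has basis $1,u$.

Suppose $C(K(m))$ is acyclic, and let $\mathcal Y'\to\mathcal Y$ be a levelwise trivial principal $K(m)$-bundle. The bar construction $[j]\mapsto\mathcal Y'\times K(m)^j$ is levelwise a split resolution of $\mathcal Y$. With the Künneth theorem it gives a spectral sequence
$$H^*\big(C(\mathcal Y')\otimes^{L}\widetilde C^*(K(\mathbb Z,m))^{\otimes j}\big)\Longrightarrow H^{*+j}C(\mathcal Y).$$
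Since $K(\mathbb Z,m)$ is connected, the lowest nonzero cohomology group of $C(\mathcal Y')$, if there is one, survives. Hence $C(\mathcal Y)$ is acyclic if and only if $C(\mathcal Y')$ is. Apply this first to $E(m)\to K(m+1)$ and then to the stages of the tower. ∎

### 2.2 Models in characteristic zero

Work over a field $k$ of characteristic zero. Let $H^{i,w}(\mathcal Y)$ be the cohomology of $O(\mathcal Y)$ in degree $i$ and weight $w$. Put $\Delta(\mathcal Y)=\bigoplus_wH^{w,w}(\mathcal Y)$.

**Lemma 2.2.**

(a) $N^iO(\mathcal Y)$ vanishes in weights less than $i$. If $H^{i,w}(\mathcal Y)\neq0$, then some monomial in the generators has degree $i$ and weight $w$.

(b) Adjoin $v$ with data $(m,w,c)$. If $w=m$, then $\Delta(\mathcal Y')$ is obtained from $\Delta(\mathcal Y)$ by freely adjoining $v$. If $w=m+1$, it is $\Delta(\mathcal Y)/(c)$. Otherwise it is $\Delta(\mathcal Y)$.

(c) The quotient $O(\mathcal Y')/O(\mathcal Y)$ vanishes in weights below $w$. In weight $w$ its cohomology has basis $v$, and the connecting map sends $v$ to $[c]$.

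*Proof.* Filter $O(\mathcal Y')$ by polynomial degree in the new coordinates. This filtration is finite in each weight. Its $j$th quotient is $O(\mathcal Y)\otimes\operatorname{Sym}^j(K(m)^\vee)$. By Eilenberg–Zilber, that quotient has cohomology $H^{*,*}(\mathcal Y)v^j$, where $v^2=0$ for odd $m$. Together with (S2) and induction, this proves (a) and (c).

The first case of (b) is the Künneth theorem. For the other cases, call weight minus degree the *excess*. Classes in the $j$th quotient have excess at least $j(w-m)$. Thus $O(\mathcal Y')/O(\mathcal Y)$ has no cohomology of excess 0. Its cohomology of excess 1 is spanned by $\Delta(\mathcal Y)v$ if $w=m+1$, and is zero otherwise. The long exact sequence gives (b). ∎

Let $B$ be a connected graded $k$-algebra of finite type, possibly with $B^1\ne0$. An *$n$-model* of $B$ is a tower $\mathcal Y$ with generators of weight at most $n$, together with an algebra map $\rho:\Delta(\mathcal Y)\to B$, such that for $w\le n$
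$$H^{i,w}(\mathcal Y)=0\quad(i\ne w),\qquad \rho:H^{w,w}(\mathcal Y)\xrightarrow{\ \cong\ }B^w .$$
We extend $\rho$ by zero to $H^{i,w}$ for $i\neq w$.

Every $n$-model extends to an $(n+1)$-model. Put $w=n+1$. First adjoin basic generators to make $\rho$ onto $B^w$, using a basis if $w=1$. Then adjoin one generator to kill each member of a homogeneous basis of $\ker(H^{*,w}\to B^w)$. These classes have degree at least 2: either their degree is $w\ge2$, or by Lemma 2.2(a) their bidegree is that of a product of at least two generators. Lemma 2.2 shows that the result is an $(n+1)$-model.

A *model* is the tower obtained by continuing indefinitely.

**Lemma 2.3.** Let $\mathcal X$ be a model of $B'$, let $\mathcal Y$ be an $n$-model of $B$, and let $\varphi:B'\to B$ be an algebra map. There is a weight-preserving map $f:\mathcal Y\to\mathcal X_{\le n}$ with $\rho f^*=\varphi\rho$. If $\mathcal Y$ is extended to a model, any such $f$ extends to a map into $\mathcal X$ with the same property.

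*Proof.* Send each basic generator to a cocycle representing its prescribed image. For any other generator, $dv=c$, the class $[f^*c]$ vanishes. Indeed, either it has positive excess, or $\rho[f^*c]=\varphi\rho[c]=0$. Let $f^*v$ be a primitive of $f^*c$ of the same weight. ∎

### 2.3 Rescaling

Let $A$ be admissible. Choose ring generators $x_i$ of degrees $n_i\geq 2$, finitely many in each degree, with those of degrees 2 and 3 forming bases. Construct a model $\mathcal X$ of $A_{\mathbb Q}$ whose basic generators are the $x_i$.

Every generator satisfies $w\le2m-2$. This is clear for basic generators. It holds for generators killing a class of excess 0, since then $w=m+1\ge4$. Any other killed class has the bidegree $(i,w)$ of a product of at least two generators. Inductively $w\le2i-4$, and $m=i-1$.

Thus $\mathcal X$ has finitely many generators in each degree, and none in degree 1. By successively multiplying the nonbasic generators by positive integers, we may assume that $\mathcal X$ is defined over $\mathbb Z$. **We fix this tower.**

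Let $e$ assign a nonnegative integer to each nonbasic generator. Write $\mathcal X[p^e]$ for the tower with generators $x_i$ and $p^{e(v)}v$. Over $\mathbb Q$ it is $\mathcal X$ with rescaled coordinates. Call $e$ *$p$-integral* if $\mathcal X[p^e]$ is defined over $\mathbb Z_{(p)}$. In that case the image of
$$H^*\operatorname{Int}(\mathcal X[p^e])\longrightarrow H^*O(\mathcal X_{\mathbb Q})=A_{\mathbb Q}$$
contains $A_{(p)}$. Call $e$ *$p$-exact* if it is $p$-integral and this image equals $A_{(p)}$.

**Lemma 2.4.** Suppose a $p$-integral $e_p$ is given for every $p$, and that for each $v$ we have $e_p(v)=0$ for almost all $p$. Then there is a simply connected CW complex $X$ of finite type with inclusions of rings
$$A\subset H^*(X;\mathbb Z)/\text{torsion}\subset A_{\mathbb Q}.$$
The first inclusion becomes an equality after localization at any $p$ for which $e_p$ is $p$-exact.

*Proof.* Rescale $v$ by $\prod_pp^{e_p(v)}$. At each $p$, the new coordinates differ by units from those of $\mathcal X[p^{e_p}]$. So the new tower is defined over $\mathbb Z$. Its integral points form a simply connected space with finitely generated homology groups. Apply Lemma 2.1. ∎

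## 3. There is no obstruction at a single prime

**Proposition 3.1.** For every admissible $A$ and every prime $p$, the function $e(v)=2(w(v)-1)$ is $p$-exact.

This implies Theorem B. Take $A$ to be the subring generated by homogeneous bases of the given $\mathbb Z_{(S)}$-algebra. Then apply Lemma 2.4, using Proposition 3.1 for $p\in S$ and $e_p=0$ otherwise.

Throughout this section $R=\mathbb Z_{(p)}$ and $q=p^2$.

### 3.1 Reduction to a Koszul complex

Let $X\subset\mathcal X(\mathbb Z)$ be defined by
$$x_i\equiv0\pmod{q^{n_i}},\qquad v\equiv0\pmod q\quad\text{for nonbasic }v.$$
The cocycles of the tower have no constant terms. Therefore $X$ is the set of integral points of a tower over $\mathbb Z$, with generators $\bar x_i=x_i/q^{n_i}$ and $v/q$. Multiplication by $q^w$ in weight $w$ identifies this tower with $\mathcal X[p^e]$ and sends $\bar x_i$ to $x_i$. In particular $e$ is $p$-integral.

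Let $P$ be the free graded-commutative $R$-algebra on the $\bar x_i$, exterior on the odd ones. Put $P^\vee_n=\operatorname{Hom}(P^n,R)$. Evaluation gives a map
$$H_n(X;R)\longrightarrow P_n^\vee. \tag{3.1}$$
Rationally it is injective, and its image is the annihilator of $\ker(P\to A_{(p)})$. **It suffices to show that the image of (3.1) is saturated.** For then $H_n(X;R)/\text{torsion}=\operatorname{Hom}(A^n,R)$, and dualizing proves the proposition.

Let $\mathcal F$ be obtained from $\mathcal X$ by adjoining generators $y_i$ of degree $n_i-1$ and weight $n_i$, with $dy_i=x_i$. It is a principal bundle over $\mathcal X$ for $\mathcal G=\prod_iK(n_i-1)$. Imposing also $y_i\equiv0\pmod{q^{n_i}}$ gives a principal $G$-bundle $F\to X$, where
$$G=\prod_i q^{n_i}K(n_i-1)(\mathbb Z).$$
This bundle is classified by the $\bar x_i$.

Let $g_i$ be the fundamental $(n_i-1)$-simplex of $K(n_i-1)$, and put
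$$\beta_i=[q^{n_i}g_i]-[0]\in N_{n_i-1}R[G].$$
The shuffle product makes $NR[G]$ a commutative differential graded algebra. Let $\Lambda$ be the free graded-commutative $R$-algebra on the cycles $\beta_i$. Then $\Lambda\to NR[G]$ is a rational quasi-isomorphism, by the rational homology of Eilenberg–Mac Lane spaces.

For a differential graded $\Lambda$-module $C$, define
$$\mathcal K(C)=(P^\vee\otimes C,\ d+\theta),\qquad\theta=\sum_i\bar x_i\otimes\beta_i .$$
Here $\bar x_i$ acts on $P^\vee$ with homological degree $-n_i$, and the Koszul sign rule applies. The complex $\mathcal K(\Lambda)$ is the Koszul resolution of $R$. Hence $H_*\mathcal K(C)=\operatorname{Tor}^\Lambda(R,C)$.

The bar construction [EM, M] gives a map
$$H_*\mathcal K(NR[F])\longrightarrow\operatorname{Tor}^{NR[G]}(R,NR[F])=H_*(X;R), \tag{3.2}$$
which is a rational isomorphism. Replacing $F$ by a point gives
$$\kappa:P^\vee=\operatorname{Tor}^\Lambda(R,R)\to H_*(BG;R)\to P^\vee .$$
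Both arrows are multiplicative for the Pontryagin products. The suspension of $\beta_i$ maps to the corresponding fundamental homology class, up to sign. Since $P^\vee$ is the divided power and exterior algebra on these classes, $\kappa$ is an automorphism of the lattice $P^\vee$.

Write an element of degree $n$ of a Koszul complex as $z=\sum_{j=0}^nz_j$, with $z_j\in P^\vee_{n-j}\otimes C_j$. Since $F$ has one vertex, $z_0\in P^\vee_n$ when $C=NR[F]$. By naturality, the composite of (3.2) and (3.1) sends $[z]$ to $\kappa(z_0)$. So it remains to prove the following.

> **(†)** If a cycle $z$ of $\mathcal K(N\mathbb Q[F])$ has $z_0\in P_n^\vee$, then some cycle of $\mathcal K(NR[F])$ has the same component $z_0$.

### 3.2 Two lattices of distributions

In each simplicial degree, $\mathcal F$ has two kinds of coordinates $u_s$. The coordinates belonging to $x_i$ and $y_i$ are together linear coordinates on $E(n_i-1)$; give them *size* $a_s=n_i$. Give all remaining coordinates size $a_s=1$. Then $F$ is defined by $u_s\in q^{a_s}\mathbb Z$. Put $\|\alpha\|=\sum a_s\alpha_s$. This is at most the weight of $u^\alpha$.

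Let $D$ be the simplicial vector space dual to $O(\mathcal F_{\mathbb Q})$. Levelwise $D=\mathbb Q[[\xi]]$, where $\xi^\alpha$ is dual to $u^\alpha/\alpha!$. Evaluation at a point $u$ is the series $\exp(\sum u_s\xi_s)$. Define
$$M=R[[\xi]],\qquad L=R[[b]],\qquad b_s=\exp(q^{a_s}\xi_s)-1 .$$

Both are simplicial submodules of $D$. The module $M$ is the $R$-dual of the divided power algebra on the $u_s$, and that algebra is preserved by integral polynomial substitutions without constant term. The module $L$ is the $R$-dual of the integer-valued polynomials on $F$, because $b^\alpha$ is dual to $\prod_s\binom{u_s/q^{a_s}}{\alpha_s}$. Dualizing Lemma 2.1 shows that
$$NR[F]\to NL\quad\text{is a quasi-isomorphism of $NR[G]$-modules.} \tag{3.3}$$

Put $\eta_s=b_s/q^{a_s}$. Since $q^{k-1}/k!\in pR$ for $k\ge2$, we have $\eta_s\in\xi_s+p\xi_s^2R[[\xi_s]]$. Hence
$$M=\prod_\alpha R\,\eta^\alpha,\qquad L=\prod_\alpha q^{\|\alpha\|}R\,\eta^\alpha,\qquad\eta^\alpha\equiv\xi^\alpha\pmod{pM}. \tag{3.4}$$
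Finally, $D$ and $M$ are the products of their weight components $D^{(w)}$ and $M^{(w)}$.

**Lemma 3.2.**

(a) For $w>0$, the map $d:N_wM^{(w)}\to N_{w-1}M^{(w)}$ is injective modulo $p$.

(b) For $j\ge0$, we have $H_i\big((L+q^jM)/L\big)=0$ whenever $i\le j$.

*Proof.* Let $\Phi_l\subset M/p$ be spanned by the $\xi^\alpha$ with $\|\alpha\|\le l$. Under a structure map, the coordinates of $E(n_i-1)$ transform linearly among themselves. A coordinate of size 1 pulls back to a linear form in coordinates of size 1, plus monomials of larger size.

So the $\Phi_l$ are simplicial submodules. They form a finite filtration in each weight, and
$$\operatorname{gr}^\Phi=\operatorname{Sym}_{\mathbb F_p}(E\oplus W).$$
Here $E=\bigoplus_iE(n_i-1)$. The module $W$ is an iterated extension of the $K(m(v))$, placed in weights $w(v)$, for the nonbasic generators $v$ of $\mathcal X$. The module $E$ is contractible compatibly with size and weight. Therefore
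$$H_*(\Phi_l/\Phi_{l-1})=H_*(\operatorname{Sym}^lW), \tag{3.5}$$
compatibly with weights.

(a) In $NE$ and $NW$, degree is at most weight. By (S2), $N(M^{(w)}/p)$ vanishes above degree $w$. In $NW$, degree is strictly less than weight. By (S2) and (3.5), $H_w(M^{(w)}/p)=0$ for $w>0$. These two facts give (a).

(b) By (3.4),
$$(L+p^kM)/(L+p^{k+1}M)\cong(M/p)/\Phi_{\lfloor k/2\rfloor}.$$
For $k\ge2j$ this has no homology in degrees at most $j$, by (S1) and (3.5) applied in each weight. Thus the modules $Q_k=(L+q^jM)/(L+p^kM)$ have no homology in these degrees, and the maps $H_{j+1}Q_{k+1}\to H_{j+1}Q_k$ are onto. By (3.4), $(L+q^jM)/L=\varprojlim Q_k$. The Milnor exact sequence gives (b). ∎

### 3.3 Proof of (†)

Let $M_{\mathcal G}$ be the analogue of $M$ for $\mathcal G$. It is a simplicial commutative ring. It acts on $M$ and $D$ by multiplication of power series, extending the translation action of $R[G]$. Let $\zeta_i\in M_{\mathcal G}$ be the linear element given by $g_i$. It has weight $n_i$, and
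$$\beta_i=\exp(q^{n_i}\zeta_i)-1\in q^{n_i}M_{\mathcal G}.$$

Call an element $z\in P^\vee\otimes ND$ of degree $n$ *small* if
$$z_j\in P^\vee_{n-j}\otimes q^jN_jM\quad\text{for all }j.$$

**Step 1: making the differential homogeneous.** Put $\theta'=\sum_i\bar x_i\otimes q^{n_i}\zeta_i$. We can write
$$\beta_i-q^{n_i}\zeta_i=q^{n_i}\zeta_i\mu_i,\qquad\mu_i\in\zeta_iR[[\zeta_i]],$$
where the products are levelwise. All faces of $\zeta_i$ and $\mu_i$ vanish. Hence $s_0\zeta_i\cdot s_1\mu_i$ has $d_1$ equal to $\zeta_i\mu_i$ and all other faces zero. So
$$\beta_i-q^{n_i}\zeta_i=dh_i\quad\text{for some }h_i\in q^{n_i}N_{n_i}M_{\mathcal G}.$$

Choose signs so that $h=\sum_i\pm\bar x_i\otimes h_i$ satisfies $dh=\theta-\theta'$. The element $h$ has degree 0. It acts locally nilpotently on $P^\vee\otimes ND$ through the shuffle product, and
$$(d+\theta')\exp(h)=\exp(h)(d+\theta).$$

If $n_i$ is odd, then $(\bar x_i\otimes h_i)^2=0$. If $n_i$ is even, then $h_i^k/k!\in q^{kn_i}NM_{\mathcal G}$, because the symmetric group permutes the $k$-fold shuffles freely without changing their terms or signs. Thus $\exp(\pm h)$ preserves smallness. It also preserves the component $z_0$.

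**Step 2: finding a small cycle.** Map the cycle in (†) to $\mathcal K(ND)$ and apply $\exp(h)$. This gives a cycle for $d+\theta'$. That differential preserves the sum of the $P^\vee$-degree and the weight. Projecting to the part where this sum is $n$, we obtain a cycle $z$ with the original $z_0$ and with
$$z_j\in P^\vee_{n-j}\otimes N_jD^{(j)}.$$
Its components satisfy
$$dz_j=-\sum_i(\bar x_i\otimes q^{n_i}\zeta_i)\,z_{j-n_i}.$$
Inductively, the right side lies in $P^\vee\otimes q^jNM^{(j)}$. By Lemma 3.2(a), so does $z_j$. Hence $z$ is small. Applying $\exp(-h)$ gives a small cycle for $d+\theta$, still with the original $z_0$.

**Step 3: moving it into $L$.** Suppose $z$ is a small cycle for $d+\theta$ whose components $z_l$ lie in $P^\vee\otimes NL$ for $l<j$. This holds for $j=1$.

Since $\theta$ preserves $P^\vee\otimes NL$, the element $z_j$ is a $d$-cycle modulo $P^\vee\otimes NL$. By Lemma 3.2(b), there is
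$$\omega\in P^\vee_{n-j}\otimes q^jN_{j+1}M\quad\text{with}\quad z_j-d\omega\in P^\vee\otimes NL.$$
Replace $z$ by $z-(d+\theta)\omega$. The components below $j$ are unchanged, and the $j$th now lies in $P^\vee\otimes NL$. The component $j+n_i$ changes by an element of $P^\vee\otimes q^{j+n_i}NM$, so the cycle remains small.

After $n$ steps we have a cycle of $\mathcal K(NL)$ with the original $z_0$. By (3.3), it is homologous to a cycle of $\mathcal K(NR[F])$. Boundaries have zeroth component zero, so $z_0$ is unchanged. This proves (†), Proposition 3.1 and Theorem B. ∎

## 4. Steenrod operations and toral algebras

From now on $A$ is finitely generated. In this section we prove that (1) implies (3), and that (3), (4) and (5) are equivalent. Primes are odd throughout.

**(1) implies (3).** Lift the generators of $A$ to $H^*(X;\mathbb Z)$. The finitely many defining relations evaluate to torsion classes. For $p$ prime to their orders, the lifts define a section of $H^*(X;\mathbb Z)/p\to A/p$. The source embeds in the unstable algebra $H^*(X;\mathbb F_p)$. ∎

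### 4.1 Detection modulo $p$

A *test map* is a graded algebra map $\varphi$ into some $B[t_1,\dots,t_r]$ as in the definition of toral. Write $\bar\varphi$ for its reduction modulo $B^{>0}$.

For a finitely generated source, it is enough that $B$ be connected and bounded above. One then replaces $B$ by the subalgebra generated by the finitely many coefficients of the images of the generators.

**Lemma 4.1.** Suppose $A/p$ is toral or embeds in an unstable algebra. Let $f,a\in A/p$ be homogeneous, with $|f|$ even and $f^ma\ne0$ for all $m\ge0$. Then some test map has $\varphi(a)\ne0$ and $\bar\varphi(f)\ne0$.

*Proof.* In the toral case, take $m$ larger than the top degrees of all the algebras $B$ in an embedding. Any factor that detects $f^ma$ works.

Now let $A/p\subset U$ with $U$ an unstable algebra. For an elementary abelian $p$-group $V$, let $T_V$ be the left adjoint of $H^*V\otimes-$ on unstable modules. We use the following results ([L]; [Sch, Chapters 3 and 6]; [HLS]).

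- $T_V$ is exact. Moreover $T_VU$ is an unstable algebra, and the unit $U\to H^*V\otimes T_VU$ is an algebra map.
- An unstable module $J$ satisfies $(T_VJ)^{\le j}=0$ for all $V$ if and only if it lies in $\mathcal{N}il_{j+1}$, the smallest localizing subcategory containing all $(j+1)$-fold suspensions.

Put $j=|a|$. Let $J$ be the intersection of the kernels of the maps $U\to H^*V\otimes(T_VU)^{\le j}$. By adjunction and exactness, $J\in\mathcal Nil_{j+1}$.

On elements of degree $j+2k$ with $k\geq0$, define an operator $\Pi$ by $\Pi y=\mathcal P^ky$. It vanishes on $(j+1)$-fold suspensions. Local nilpotence of $\Pi$ passes to submodules, quotients, extensions and sums. So $\Pi$ is locally nilpotent on $J$.

If $Q>j$ is a power of $p$, the Cartan formula and instability give
$$\Pi(f^Qa)=f^{pQ}a .$$
Thus $f^Qa\notin J$. So for some $V$, the element $f^Qa$ has nonzero image in $H^*V\otimes C$, where $C=(T_VU)^{\le j}$.

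The ring $C^0$ satisfies $c^p=c$, so its localizations at maximal ideals are all $\mathbb F_p$. After localizing at a suitable maximal ideal, we may assume that $C$ is connected and the image is still nonzero. Since $H^*V$ is the tensor product of $\mathbb F_p[t_1,\dots,t_r]$ and an exterior algebra, we obtain a test map with $\varphi(f^Qa)\neq0$.

If $\bar\varphi(f)=0$, then $\varphi(f)$ is a sum of even terms, each containing an exterior generator or an element of $C^{>0}$. The $Q$th power of each term vanishes. Hence $\varphi(f)^Q=0$, a contradiction. ∎

### 4.2 Spreading out

Let $\Bbbk=\prod_p\mathbb F_p/\mathcal U$ be a nonprincipal ultraproduct. It is a field of characteristic zero. "Most $p$" will mean a set of primes belonging to $\mathcal U$. A finitely generated subring $R_0\subset\Bbbk$ is finitely presented. So its inclusion is induced by homomorphisms $R_0\to\mathbb F_p$, defined for most $p$.

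We use generic freeness in the form of Hochster and Roberts [HR, Lemma 8.1].

> **(GF)** Let $R_0$ be a Noetherian domain, and let $R_0\to R_1\to R_2$ be maps of finite type between commutative rings. Let $E$ be a finite $R_2$-module and $E'\subset E$ a finite $R_1$-submodule. Then $E/E'$ becomes free over $R_0$ after inverting one nonzero element of $R_0$.

Suppose $A_\Bbbk$ is toral. An embedding is defined over some finitely generated $R_0\subset\Bbbk$:
$$\varphi=(\varphi_l):A_{R_0}\hookrightarrow\prod_lB_l[t_1,\dots,t_r], \tag{4.1}$$
with each $B_l$ connected and finite free over $R_0$. Apply (GF) with $R_1$ the polynomial ring on the even generators of $A$, and $R_2$ the even part of the target. After localizing $R_0$, the map (4.1) is split injective as a map of $R_0$-modules. It then remains split injective after every base change.

**(5) implies (4).** If (4) fails, choose $\mathcal U$ containing the infinite set of primes at which $A/p$ is not toral. Reducing (4.1) modulo most $p$ gives a contradiction. ∎

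### 4.3 Each of (3) and (4) implies (5)

Assume the conclusion of Lemma 4.1 for almost all $p$, and fix $\Bbbk$.

**Claim.** Every nonzero homogeneous ideal $J\subset A_\Bbbk$ contains a homogeneous $a\ne0$ such that some test map is injective on $A_\Bbbk a$.

*Proof.* Choose a nonzero homogeneous $a\in J$ with maximal annihilator. Then $A_\Bbbk/\operatorname{Ann}(a)$ is a commutative domain. Choose even generators $x_1,\dots,x_\delta$ of $A$ that form a transcendence basis for it. The map
$$\Bbbk[x_1,\dots,x_\delta]\to A_\Bbbk,\qquad f\mapsto fa,$$
is injective. Write $a=(a_p)$. By (GF), the corresponding map $f\mapsto fa_p$ over $\mathbb F_p$ is injective for most $p$.

Apply Lemma 4.1 to $a_p$ and to the product of all nonzero homogeneous elements of $\mathbb F_p[x_1,\dots,x_\delta]$ of degree at most $p$. We obtain
$$\varphi_p:A/p\to B_p[t_1,\dots,t_{r_p}]$$
such that $\varphi_p(a_p)\ne0$ and $\bar\varphi_p$ kills none of those elements. We may truncate $B_p$ above degree $|a|$. Let $B$ be the degreewise ultraproduct of the $B_p$. It is connected and bounded above.

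The numbers $r_p$ may be unbounded, so we restrict to subspaces. Let $z=(z_1,\dots,z_r)$ be a finite tuple in $\prod_p\mathbb F_p^{r_p}/\mathcal U$. Substituting $t=\sum_js_jz_{j,p}$ and passing to the ultraproduct gives a test map
$$\varphi_z:A_\Bbbk\to B[s_1,\dots,s_r].$$
Appending vectors to $z$ can only decrease the kernels of $\varphi_z$ and $\bar\varphi_z$.

A nonzero polynomial of degree less than $p$, with coefficients in an $\mathbb F_p$-vector space, is nonzero at some $\mathbb F_p$-point. Therefore some $\varphi_z$ detects $a$. Likewise each nonzero homogeneous $f\in\Bbbk[x_1,\dots,x_\delta]$ is detected by some $\bar\varphi_z$.

The kernels of the $\bar\varphi_z$ on $\Bbbk[x_1,\dots,x_\delta]$ thus form a downward directed family of prime ideals with zero intersection. A member of least height is zero. Hence a single $\varphi=\varphi_z$ has $\varphi(a)\ne0$ and $\bar\varphi$ injective on $\Bbbk[x_1,\dots,x_\delta]$.

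Suppose $\varphi$ is not injective on $A_\Bbbk a\cong A_\Bbbk/\operatorname{Ann}(a)$. Every nonzero ideal of this domain meets $\Bbbk[x_1,\dots,x_\delta]$ nontrivially, because the domain is algebraic over that subring. So $\varphi(f)\varphi(a)=0$ for some $f$ with $\bar\varphi(f)\ne0$. Taking the component of $\varphi(a)$ of lowest $B$-degree gives a contradiction. ∎

Put $J_1=A_\Bbbk$. As long as $J_l\ne0$, choose $a_l\in J_l$ and $\varphi_l$ as in the claim, and set $J_{l+1}=J_l\cap\ker\varphi_l$. The sum of the nonzero ideals $A_\Bbbk a_l$ is direct. Since $A_\Bbbk$ is Noetherian, the process stops. The resulting finitely many test maps are jointly injective, which proves (5). ∎

We now have $(2)\Rightarrow(1)\Rightarrow(3)\Rightarrow(5)\Leftrightarrow(4)$. The remaining implications, including $(5)\Rightarrow(3)$, follow from $(5)\Rightarrow(2)$, which we prove next.

## 5. Combining all primes

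**Lemma 5.1.** Let $\mathcal Y$ be a finite tower over $\mathbb Z_p$ whose generators have weight at most $n$. Every class in $H^i\operatorname{Int}(\mathcal Y)$ is represented by a cocycle all of whose monomials have weight at most $ni$.

*Proof.* Filter $\operatorname{Int}(\mathcal Y)$ by the largest weight of a monomial. By the binomial basis, the $w$th quotient is the weight $w$ part of the divided power algebra on the coordinates.

Filter this quotient by the divided powers of the augmentation ideal. Its pieces are dual to the weight $w$ parts of $\operatorname{Sym}^jV$ with $w/n\le j\le w$, where $V$ is the simplicial tangent space at the origin. Since $V_0=0$, fact (S1) shows that they have no cohomology in degree $i$ when $w>ni$. So the top weight of a cocycle can be lowered by subtracting coboundaries until it is at most $ni$. ∎

Let $B$ be a connected finite free graded $\mathbb Z_p$-algebra. Let $\mathcal Y$ be a finite tower over $\mathbb Z_p$, with an algebra map $\rho:\Delta(\mathcal Y_{\mathbb Q_p})\to B\otimes\mathbb Q_p$. Call $\mathcal Y$ *tight* if
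$$\rho\big(H^*\operatorname{Int}(\mathcal Y)\big)\subset B .$$

**Lemma 5.2.** Let $\mathcal Y$ be tight. Let $\mathcal Y'$ be obtained over $\mathbb Q_p$ by adjoining a nonbasic generator $v$, and suppose $\rho$ factors through $\Delta(\mathcal Y')$. After $v$ is replaced by $p^kv$ for large $k$, the tower $\mathcal Y'$ is defined over $\mathbb Z_p$ and is tight.

*Proof.* The rescaled tower $\mathcal Y'_k$ is defined over $\mathbb Z_p$ for large $k$. As $k$ grows, the rings $\operatorname{Int}(\mathcal Y'_k)$ decrease. A polynomial lying in all of them is bounded as the new coordinates range over $\mathbb Q_p$, so it does not depend on them. The intersection is therefore $\operatorname{Int}(\mathcal Y)$.

Fix $i$, and let $n$ bound the weights of the generators of $\mathcal Y'$. Consider the cocycles $c\in N^i\operatorname{Int}(\mathcal Y'_k)$ whose monomials have weight at most $ni$ and for which $\rho[c]\notin B$. They form a compact subset of a fixed finite-dimensional $\mathbb Q_p$-vector space. These compact sets decrease with $k$, and their intersection is empty because $\mathcal Y$ is tight. So they are empty for large $k$.

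Only finitely many $i$ have $B^i\neq0$, and Lemma 5.1 finishes the proof. ∎

**Proposition 5.3.** Assume (5). For every $n$ and almost all $p$, there is a $p$-exact function that vanishes on all generators of weight at most $n$.

*Proof.* Suppose this fails for an infinite set $\Sigma$ of primes. Choose a nonprincipal ultrafilter containing $\Sigma$, and a split embedding (4.1) over a subring $R_0$ of the resulting field $\Bbbk$. Increasing $n$ preserves the failure. So we may assume that $n\ge2$, that all $n_i\le n$, and that every $B_l$ vanishes above degree $n$.

*Choosing a prime.* Over $\Bbbk$, choose $n$-models $\mathcal Y_l$ of the $B_l$. Then $K(2)^r\times\mathcal Y_l$ is an $n$-model of $B_l[t_1,\dots,t_r]$. Lemma 2.3 gives maps
$$f_l:K(2)^r\times\mathcal Y_l\to\mathcal X_{\le n}$$
inducing the $\varphi_l$.

By Lemma 2.2(a), in each weight $w\le n$ the map $\rho$ is a quasi-isomorphism from a bounded complex of finite-dimensional spaces to $B_l^w$, placed in degree $w$. Enlarge $R_0$ so that the $\mathcal Y_l$, the $f_l$, these quasi-isomorphisms, and contractions of their cones are all defined over $R_0$. This involves finitely many coefficients. Multiplicativity of $\rho$ and the relations $\rho f_l^*=\varphi_l\rho$ are then identities over $R_0$.

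Since $R_0$ is a finitely generated domain of characteristic zero, we may localize it further so that it is smooth over $\mathbb Z$. Choose $p\in\Sigma$ with $p>n^2$ for which there is a homomorphism $R_0\to\mathbb F_p$. By smoothness it lifts to $R_0\to\mathbb Z_p$.

Base change all the data along this lift. We now have a split embedding (4.1) over $\mathbb Z_p$, towers $\mathcal Y_l$ over $\mathbb Z_p$ that are $n$-models over $\mathbb Q_p$, and maps $f_l$ over $\mathbb Z_p$.

*Each $\mathcal Y_l$ is tight.* Only degrees $i\le n$ matter. By Lemma 5.1, a class in such a degree is represented by an integer-valued polynomial of degree at most $n^2<p$. Such a polynomial has coefficients in $\mathbb Z_p$. So does its component of weight $i$, and $\rho$ sends that component into $B_l$.

*Extending to all weights.* Extend each $\mathcal Y_l$ to a model over $\mathbb Q_p$. No further basic generators are needed. By Lemma 5.2, we can rescale the new generators one at a time so that every finite stage is defined over $\mathbb Z_p$ and is tight. By Lemma 2.3, each $f_l$ extends over $\mathbb Q_p$ to a map into $\mathcal X$.

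Put $e(v)=0$ in weights at most $n$. For the remaining generators of $\mathcal X$, choose $e(v)$ successively so large that $\mathcal X[p^e]$ is defined over $\mathbb Z_{(p)}$ and all the cochains $f_l^*(p^{e(v)}v)$ have coefficients in $\mathbb Z_p$. Then every $f_l$ is a map into $\mathcal X[p^e]$ defined over $\mathbb Z_p$.

*The function $e$ is $p$-exact.* Let $a\in A_{\mathbb Q}$ be represented by a cocycle of $\operatorname{Int}(\mathcal X[p^e])$. Its pullback under $f_l$ is an integer-valued cocycle on $K(2)^r\times\mathcal Y_l'$, for some finite stage $\mathcal Y'_l$. By Lemma 2.1 and the Künneth theorem,
$$H^*\operatorname{Int}(K(2)^r\times\mathcal Y'_l)=\mathbb Z_p[t_1,\dots,t_r]\otimes H^*\operatorname{Int}(\mathcal Y'_l).$$
Tightness gives $\varphi_l(a)\in B_l[t_1,\dots,t_r]$ for every $l$. Since (4.1) is split injective over $\mathbb Z_p$,
$$a\in A_{\mathbb Z_p}\cap A_{\mathbb Q}=A_{(p)}.$$
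So $e$ is $p$-exact, contradicting $p\in\Sigma$. ∎

**(5) implies (2).** For each $p$, let $n(p)$ be the largest integer in $[0,p]$ such that some $p$-exact function vanishes in weights at most $n(p)$. It exists by Proposition 3.1. Choose such a function $e_p$.

By Proposition 5.3, $n(p)\to\infty$. So for each $v$ we have $e_p(v)=0$ for almost all $p$. Lemma 2.4 gives a simply connected complex $X$ of finite type for which $A\subset H^*(X;\mathbb Z)/\text{torsion}$ is an equality at every prime. This completes the proof of Theorem A. ∎

## 6. Proofs of the corollaries

**Corollary C.** Condition (5) depends only on $A_{\mathbb Q}$, passes to subalgebras, and holds if $A_{\mathbb Q}$ is toral.

If $A$ has finite rank, then $A_{\mathbb Q}$ is toral with $r=0$. Take $X$ as in Theorem A(2), and let $d$ be the top degree of $A$. A homology decomposition of $X$ gives a finite simply connected complex $X'$ with no homology above $d$, and a map $X'\to X$ that is a homology isomorphism through degree $d$. This map is an isomorphism on cohomology modulo torsion. ∎

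**Corollary D.** Work first over a field $k$ of characteristic zero. Let $\varphi:\operatorname{Sym}V_k\to B[t_1,\dots,t_r]$ be a test map, and put $W=\ker(\bar\varphi|_{V_k})$. Choose a basis $x_1,\dots,x_s$ of a complement of $W$. After a $B$-algebra automorphism of the target, $\varphi(x_i)=t_i$, while $\varphi(W)\subset B$. So $\ker\varphi$ is cylindrical. Conversely, the quotient by a cylindrical ideal has the form $B[t_1,\dots,t_s]$.

Hence $A_k$ is toral exactly when $I_k$ is a finite intersection of cylindrical ideals. With Corollary C, this proves sufficiency.

Now suppose $A$ is realizable, so that each $I_\Bbbk$ is such an intersection. Cylindrical ideals are primary, with radical $(W)$, and they remain cylindrical under field extension. It follows that the associated primes of $I_{\overline{\mathbb Q}}$ are generated by linear forms and are defined over $\Bbbk\cap\overline{\mathbb Q}$.

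These primes form a finite Galois-stable set. Their fields of definition therefore generate a Galois number field, which embeds in every $\Bbbk$. The minimal polynomial of a primitive element then has a root modulo almost every prime. By Chebotarev's theorem it is linear. So all the associated primes $(W)$ are defined over $\mathbb Q$.

For each such $W$, fix a rational complement and regard $\operatorname{Sym}V$ as a polynomial ring over $\operatorname{Sym}W$. Let $J_{W,m}$ be generated by $(W)^m$ and the coefficients of all elements of $I$. It is the smallest ideal extended from $\operatorname{Sym}W$ that contains $I+(W)^m$, and its formation commutes with field extension.

Comparison with an irredundant cylindrical decomposition over $\Bbbk$ shows that $I_\Bbbk=\bigcap_W(J_{W,m})_\Bbbk$ for large $m$. Hence $I=\bigcap_WJ_{W,m}$. ∎

**Corollary E.** A toral domain embeds in a single $B[t_1,\dots,t_r]$, because finitely many nonzero ideals in a domain have nonzero intersection. It then embeds in $k[t_1,\dots,t_r]$, because $B^{>0}$ is nilpotent.

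For almost all $p$, the ring $A(Z,d)/p$ is a domain. A graded embedding of it in a polynomial ring on generators of degree 2 is exactly a dominant parametrization by forms of degree $d$. So the criterion is Theorem A(4).

A parametrization over $\mathbb Q$ of degree $d_0$ gives one of every degree $d\ge d_0$, on multiplying all the forms by a power of one variable. Corollary C then applies. Conversely, if $A(Z,d)$ is realizable, Theorem A(5) gives a dominant parametrization over a field of characteristic zero. This specializes to one over $\overline{\mathbb Q}$. ∎
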